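\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb}
\usepackage{mathptmx}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\dir}{dir}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\ini}{in}
\DeclareMathOperator{\Proj}{Proj}

\newtheorem{thm}{\bf Theorem}[section]
\newtheorem{lem}[thm]{\bf Lemma}
\newtheorem{cor}[thm]{\bf Corollary}
\newtheorem{prop}[thm]{\bf Proposition}
\theoremstyle{definition}
\newtheorem{rem}[thm]{\bf Remark}

\title[Quadratic triangulations of multiples of polytopes]{Quadratic
triangulations of multiples of lattice polytopes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that every sufficiently large multiple $cP$ of a lattice
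polytope $P$ has a regular unimodular flag triangulation, so that its
toric ideal has a squarefree quadratic initial ideal. In fixed
dimension the threshold for $c$ is polynomial in the volume of $P$.
This strengthens theorems of Knudsen--Mumford--Waterman and of Liu.
\end{abstract}

\maketitle

\section{Introduction}

A lattice polytope can be studied through its triangulations or
through its toric ideal, and Gr\"obner bases translate between the
two. The most favorable case is that of a \emph{quadratic}
triangulation, that is, one which is regular, unimodular and flag.
The algebra of the polytope then degenerates to a Stanley--Reisner
ring with quadratic relations, and is therefore normal and Koszul.
Sturmfels \cite{ST96}, De Loera--Rambau--Santos \cite{DRS} and
Haase--Paffenholz--Piechnik--Santos \cite{HPPS} give accounts of
this subject.

From dimension $3$ on, a lattice polytope $P$ need not have any
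unimodular triangulation, but its multiples $cP$ behave better. By
the theorem of Knudsen, Mumford and Waterman \cite{KKMS}, some
multiple has a regular unimodular triangulation. The effective
version in \cite{HPPS} gives a doubly exponential bound for the
factor. Liu \cite{LIU} proved that $cP$ has a unimodular
triangulation for all large $c$; for dimension $3$ see
Kantor--Sarkaria \cite{KS} and Santos--Ziegler \cite{SZ}. On the
algebraic side, the algebra of $cP$ is Koszul for $c\ge\dim P$ by
Bruns--Gubeladze--Trung \cite{BGT}, and high Veronese subalgebras have
quadratic initial ideals by Eisenbud--Reeves--Totaro \cite{ERT}. These
initial ideals need not be squarefree. To our knowledge it has
remained open whether every lattice polytope has even one multiple
with a quadratic triangulation. We refer to \cite{HPPS} for the
problems on dilations.

We answer this question affirmatively, for all large factors and with
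a polynomial bound. If $P$ has dimension $d$ and normalized volume
$V$, then $cP$ has a quadratic triangulation for every integer
$$
c\ \ge\ (V^{\gamma}+d)^2,\qquad \gamma=(2d+5)\ln(4d+3);
$$
see Theorem \ref{main}. If $P$ itself has a regular unimodular
triangulation, then $c\ge d+1$ suffices.

The method has a parallel in the work of Bruns, Koch and R\"omer \cite{BKR}
on monoidal complexes. Each cone of such a complex carries its own
monoid, and the subdivision and the initial ideal defined by a weight
can be found one face at a time. We give each simplex of a
triangulation the lattice generated by its vertices, and build a
weight by induction on the number of faces. In this way a single
dilation reduces the volumes of all non-unimodular simplices by a
fixed factor, and regularity is never lost.

Several ingredients are taken from earlier work. Lowering volumes by
shells around a box point goes back to \cite{KKMS}; see also
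\cite{HPPS}. The treatment of two coprime factors by Cayley polytopes
and the use of box points in layers of a dilated simplex follow ideas
of Liu \cite{LIU} and Adiprasito--Liu--Temkin \cite{ALT}. The last
step uses the sorting of monomials from \cite[Chapter 14]{ST96}. Our
terminology is that of \cite{BKR} and \cite{DRS}.

\section{Weights and flow polytopes}
\label{weights}

A \emph{weighted set} $(A,w)$ is a finite set of points together with
a function $w\colon A\to\R$. If $A$ contains the vertices of a
polytope $K$, then the lower faces of
$\conv\{(a,w(a)):a\in A\cap K\}$ project onto a subdivision of $K$. We
say that $(A,w)$ \emph{defines} this subdivision, and call it
\emph{regular}. Its restriction to a face of $K$ is again defined by
$(A,w)$. The convex function whose graph is formed by the lower faces
is a \emph{support function} of the subdivision.

For functions $w_1,\dots,w_n$ on $A$ we write $(w_1,\dots,w_n)$ for
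the weight $\sum_i\eta^{i-1}w_i$, where $\eta>0$ is small enough for
the finitely many polytopes under consideration. It defines the
subdivision obtained by first subdividing with $w_1$, then subdividing
each cell with $w_2$, and so on. At each stage only the points lifted
to lower faces are retained \cite[Section 2.3]{DRS}. Let $\one_B$
denote the indicator function of $B$. If $A=\{a_1,\dots,a_n\}$, then
$(-\one_{\{a_1\}},\dots,-\one_{\{a_n\}})$ is a \emph{pulling weight}.

\begin{lem}
\label{glue}
Let $\Sigma$ be a regular subdivision of a polytope $Q$, and let
$(A,w)$ be a weighted set such that $A\subset Q$ contains the vertices
of $\Sigma$. Then the subdivisions defined by $(A,w)$ on the cells of
$\Sigma$ form a regular subdivision of $Q$.
\end{lem}

\begin{proof}
Use the weight $(f,w)$, where $f$ is a support function of $\Sigma$.
\end{proof}

Let $\dir K$ be the vector space parallel to the affine hull of $K$.
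If $D$ is a lattice and $\dir K$ is spanned by elements of $D$, we set
$D_K=D\cap\dir K$. For a simplex $\rho$ with this property and with
vertices $p_0,\dots,p_n$, let $\vol_D(\rho)$ be the absolute value of
the determinant of $p_1-p_0,\dots,p_n-p_0$ in a basis of $D_\rho$. A
point has volume $1$. The vertices need not lie in one coset of $D$,
so the volume may be less than $1$. A triangulation of $K$ is
\emph{small} (with respect to $D$) if $\vol_D(\rho)\le1$ whenever
$\rho$ is a maximal simplex of its restriction to a face of $K$. Here
$K$ counts as a face of itself.

Now suppose that $D$ is identified with the group of integral
circulations of a finite directed graph. Let $f_e\colon\R D\to\R$ be
the flow on the arc $e$. A \emph{flow polytope} with base point $p$ is
a nonempty set
$$
p+\{z\in\R D:\ \alpha_e\le f_e(z)\le \beta_e\text{ for all }e\},
\qquad \alpha_e,\beta_e\in\Z .
$$
Its points in $p+D$ are its \emph{flow points}. They include all
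vertices, since the incidence matrix of a directed graph is totally
unimodular \cite[Chapter 19]{SCH}. Faces of flow polytopes are flow
polytopes. The first part of the next lemma is well known; see
\cite{HPPS}.

\begin{lem}
\label{flow}
Let $G$ and $G'$ be flow polytopes for the same graph, with possibly
different base points.
\begin{enumerate}
\item On the flow points of $G$, the weight $\sum_e f_e(x-p)^2$,
followed by any pulling weight, defines a triangulation in which all
simplices have $\vol_D=1$.
\item The subgroup $D_G+D_{G'}$ is saturated in $D$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) The hyperplanes $f_e(x-p)\in\Z$ cut $G$ into flow polytopes. As
their vertices are flow points, they are the cells defined by the
quadratic weight. Let $H$ be a face of a cell. Every facet of $H$ is
given by an integral value of some $f_e(x-p)$, and at the remaining
vertices of $H$ this value changes by $1$. So these vertices have
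lattice distance $1$ from the facet. By induction on $\dim H$, every
pulling triangulation of $H$ is unimodular.

(2) Let $S$ be the set of arcs whose flow is not constant on $G$.
Then $\dir G$ is the space of circulations supported on $S$. Define
$S'$ likewise. Suppose that $z\in D$ is the sum of $y\in\dir G$ and
$y'\in\dir G'$. Outside $S\cap S'$ the flows of $y$ are integers.
Choose a vertex $\tilde y\in D$ of the flow polytope with base point
$0$ and bounds $\lfloor f_e(y)\rfloor$, $\lceil f_e(y)\rceil$. It
agrees with $y$ outside $S\cap S'$. Hence $\tilde y\in D_G$ and
$z-\tilde y\in D_{G'}$.
\end{proof}

Next we fill the shell between two flow polytopes. Let the flow
polytope $K$ be given in $p+\R D$ by inequalities $\lambda_i\ge0$,
where the $\lambda_i$ are affine functions whose linear parts are
integral on $D$. For a choice of \emph{offsets} $q_i\in[0,1)$ we set
\begin{align*}
K'&=\{x\in K:\lambda_i(x)\ge q_i\text{ for all }i\},\\
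K^0&=\{x\in K:\lambda_i(x)=0\text{ for some $i$ with }q_i>0\},\\
\widehat K&=\{(x,\theta)\in K\times[0,1]:
\lambda_i(x)\ge\theta q_i\text{ for all }i\}.
\end{align*}
The offsets are \emph{admissible} if $K'$ is a flow polytope for the
same graph and $\widehat K$ has no vertex with $0<\theta<1$. A linear
form is \emph{generic} if it does not vanish identically on any
nonzero space $\dir G\cap\dir G'$, where $G$ is a face of $K$ and $G'$
is a face of $K'$.

\begin{prop}
\label{shell}
Suppose that the offsets are admissible and that $\ell$ is generic.
Let $(A,w)$ and $(A',w')$ be weighted sets with $A\subset K^0$ and
$A'\subset K'$. Assume that $(A,w)$ defines a small triangulation of
every face of $K$ contained in $K^0$, and that $(A',w')$ defines a
small triangulation of $K'$. Then the weight
$$
(-\one_{A'},\ \ell\cdot\one_{A'},\ w\cup w')
$$
on $A\cup A'$ defines a small triangulation of $K$. Each of its
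maximal simplices belongs to the given triangulation of $K'$ or has
$\vol_D\le\max_i q_i$.
\end{prop}

\begin{proof}
The upper boundary of $\widehat K$ is the graph of the concave
function
$$
j(x)=\min\bigl(\{1\}\cup\{\lambda_i(x)/q_i:q_i>0\}\bigr).
$$
We have $j=0$ on $A$ and $j=1$ on $A'$. By admissibility all vertices
of the graph lie over $A\cup A'$. So the first weight subdivides $K$
into the domains of linearity of $j$. If $K'$ is one of them, it is
left intact by $\ell$ and then triangulated by $w'$. Every other
maximal cell is the projection of a face $\lambda_i=\theta q_i$ of
$\widehat K$ with $q_i>0$. It is therefore the convex hull of
$$
K\cap\{\lambda_i=0\}\quad\text{and}\quad K'\cap\{\lambda_i=q_i\},
$$
and its points in $A\cup A'$ lie in these two faces.

The second weight divides this cell into maximal cells
$\conv(G\cup G')$. Here $G$ and $G'$ are the faces of the two displayed
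polytopes on which $\xi$ and $\xi+\ell$, respectively, are minimal,
for some linear form $\xi$. Thus $\ell$ vanishes on
$\dir G\cap\dir G'$, and this space is zero. As $\lambda_i$ takes
different constant values on $G$ and $G'$, the cell is their join. The
third weight triangulates it by the joins $\rho*\rho'$ of the
simplices of the given triangulations of $G$ and $G'$.

The group $D_G\oplus D_{G'}$ has corank $1$ in $D_K$ and is saturated
by Lemma \ref{flow}. Hence it is the kernel of the linear part of
$\lambda_i$ on $D_K$. The image of this map is $n\Z$ for an integer
$n\ge1$. For maximal $\rho$ and $\rho'$ it follows that
$$
\vol_D(\rho*\rho')=\frac{q_i}{n}\vol_D(\rho)\vol_D(\rho')\le q_i .
$$

It remains to consider a proper face $H$ of $K$. If $H\subset K^0$,
then it carries the triangulation defined by $(A,w)$. Otherwise $H$ is
cut out by equations $\lambda_i=0$ with $q_i=0$. The part of
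$\widehat K$ over $H$ is then a face of $\widehat K$. It contains a
point with $\theta>0$, and hence a vertex with $\theta=1$. So
$H\cap K'$ is a nonempty face of $K'$, and the argument above applies
to $H$ in place of $K$.
\end{proof}

Admissibility will be checked by the following observation.

\begin{rem}
\label{tower}
Let $\varphi$ be a nonnegative affine function on a polytope $\Pi$,
and let $n\ge1$. The polytope
$\{(b,y)\in\Pi\times\R_+^n:\sum_i y_i=\varphi(b)\}$ is the convex hull
of the images of the $n$ affine maps $b\mapsto(b,\varphi(b)e_i)$.
Therefore all its vertices lie over vertices of $\Pi$.
\end{rem}

\section{Cayley polytopes and monoidal complexes}
\label{cayley}

From now on $d\ge1$, and $\eps=1/(2d+5)$. Let $P_1,P_2\subset\R^d$ be
lattice polytopes of dimension $d$. Their \emph{Cayley polytope} is
$$
P_1*P_2=\conv\bigl(P_1\times\{e_1\}\cup P_2\times\{e_2\}\bigr)
\subset\R^d\times\R^2 .
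$$
Let $C$ be the cone over it, and let $\pi=(\pi_1,\pi_2)$ be the
projection to $\R^2$. The fiber of $C$ over $(a,b)\in\R_+^2$ is
$aP_1+bP_2$.

We fix a regular lattice triangulation $T$ of $P_1*P_2$ and identify
its simplices with their vertex sets. The vertex set of $T$ is
$E=E_1\cup E_2$, where $\pi(E_i)=\{e_i\}$. We write
$\sigma_i=\sigma\cap E_i$; note that $|\sigma_i|\le d+1$ for
$\sigma\in T$. The monoids $\N\sigma$ form a free monoidal complex in
the sense of \cite{BKR}. Every $x\in C$ has unique coordinates
$x_v\ge0$ such that $x=\sum_{v\in E}x_vv$ and
$\supp x=\{v:x_v>0\}$ belongs to $T$. The \emph{multiplicity}
$$
\mu(\sigma)=[\Z^{d+2}\cap\R\sigma:\Z\sigma]
$$
is the usual normalized volume of $\sigma$. A standard counting
argument produces box points whose coefficients stay away from $0$
and $1$.

\begin{lem}
\label{box}
If $\mu(\sigma)>1$, then there are a nonempty face $F\subset\sigma$
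and a point $g=\sum_{v\in F}q_vv\in\Z^{d+2}$ with
$\eps\le q_v\le1-\eps$ for all $v\in F$.
\end{lem}

\begin{proof}
Choose an element of prime order $p$ in
$(\Z^{d+2}\cap\R\sigma)/\Z\sigma$. Let $F$ be the set of vertices at
which its coefficient is nonzero in $\R/\Z$. As we run through its
$p-1$ nonzero multiples, the coefficient at $v\in F$ runs through
$1/p,\dots,(p-1)/p$. An integer $a<\eps p$ satisfies
$(2d+5)a\le p-1$. So at most $2\eps(p-1)$ of these fractions lie
outside $[\eps,1-\eps]$. Since $2\eps|F|\le2\eps(d+2)<1$, some multiple
is suitable for all $v\in F$.
\end{proof}

Our aim is to triangulate the cross section
$$
Q=\{x\in C:\ \pi(x)=(2d+s,\,2d+1+s)\text{ for some }s\in[0,1]\}.
$$
The polytopes $Q_\sigma=Q\cap\R_+\sigma$ and their faces form a regular
subdivision of $Q$. We have $Q_\sigma\ne\emptyset$ exactly when
$\sigma$ is \emph{mixed}, which means that $\sigma_1$ and $\sigma_2$
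are nonempty. On $Q_\sigma$ we measure volumes with the lattice
$$
D_\sigma=\{z\in\Z\sigma:\pi_1(z)=\pi_2(z)\}.
$$
Since $D_\tau=D_\sigma\cap\R\tau$ for $\tau\subset\sigma$, these
measurements agree on common faces. We denote them all by $\vol$.

Consider a directed triangle. Replace its first arc by parallel arcs
indexed by $\sigma_1$, and its second arc by parallel arcs indexed by
$\sigma_2$. Then $D_\sigma$ is the group of integral circulations: the
arc $v$ carries $z_v$, and the third arc carries $\pi_1(z)$. Thus
$Q_\sigma$ is a flow polytope with flow points
$Q_\sigma\cap\Z\sigma$.

Let $F$ and $g$ be as in Lemma \ref{box}, and set $q_v=0$ for
$v\notin F$. The numbers $h_i=\pi_i(g)=\sum_{v\in F_i}q_v$ are
integers. They satisfy $0<h_i<|F_i|$ if $F_i\neq\emptyset$, and so
$0\le h_i\le d$ in any case. For mixed $\sigma\supset F$ we put
$$
Q'_\sigma=\{x\in Q_\sigma:\ x_v\ge q_v\text{ for all }v\in\sigma\}.
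$$
We triangulate these inner polytopes first.

\begin{lem}
\label{inner}
There is a weighted set $(A',w')$ with
$A'\subset\Z^{d+2}\cap\bigcup_\sigma Q'_\sigma$ that defines on every
$Q'_\sigma$ a small triangulation whose maximal simplices have
$\vol\le1-\eps$. Here $\sigma$ runs through the mixed simplices
containing $F$.
\end{lem}

\begin{proof}
Set $(k_1,k_2)=(2d-h_1,\,2d+1-h_2)$. It is enough to treat the
translates
$$
R_\sigma=Q'_\sigma-g=
\{z\in\R_+\sigma:\ \pi(z)=(k_1+s,k_2+s),\ s\in[0,1]\}.
$$
About $k_1$ and $k_2$ we use only that $k_i\ge\max(h_i,1)$. So we may
assume that $F_1\neq\emptyset$, and then $|F_1|\ge2$. Fix
$v_0\in F_1$, and put
$$
q=q_{v_0},\qquad u(z)=\sum_{v\in E_1\setminus\{v_0\}}z_v .
$$
Note that $u(g)=h_1-q$ and that $z_{v_0}=k_1+s-u$ on $R_\sigma$. We
modify the graph by letting the arcs in $\sigma_1\setminus\{v_0\}$
start at a new node, which is reached from their old tail by one new
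arc. The group of circulations is still $D_\sigma$, and the new arc
carries $u$.

The hyperplanes $u=h_1,\dots,u=k_1$ cut $R_\sigma$ into the flow
polytopes
$$
K_{h_1}=R_\sigma\cap\{u\le h_1\},\qquad
K_t=R_\sigma\cap\{t-1\le u\le t\}\quad(h_1<t\le k_1+1).
$$
We describe $K_t$ by the following inequalities, with the offsets
shown.
$$
\begin{array}{l|l|c}
\text{inequality}&\text{used for}&\text{offset}\\ \hline
s\ge0,\quad 1-s\ge0&\text{all }t&0\\
z_v\ge0\quad(v\in\sigma\setminus\{v_0\})&\text{all }t&q_v\\
t-u\ge0&t\le k_1&q\\
z_{v_0}\ge0&t=k_1+1&q\\
u-(t-1)\ge0&t>h_1&1-q
\end{array}
$$

Let us check admissibility. In the coordinates $\theta,s,u$ and
$y_v=z_v-\theta q_v$ for $v\in\sigma\setminus\{v_0\}$, the polytope
$\widehat K_t$ is given by $(\theta,s,u)\in\Pi_t$, $y_v\ge0$ and
\begin{equation}
\label{sizes}
\sum_{v\in\sigma_1\setminus\{v_0\}}y_v=u-\theta(h_1-q),\qquad
\sum_{v\in\sigma_2}y_v=k_2+s-\theta h_2 .
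\end{equation}
Here $\Pi_t$ is the prism or tetrahedron with the following vertices,
where $s\in\{0,1\}$:
$$
\begin{array}{ll}
(0,s,0),\ (0,s,t),\ (1,s,t-q)&\text{if }t=h_1,\\
(0,s,t-1),\ (0,s,t),\ (1,s,t-q)&\text{if }h_1<t\le k_1,\\
(0,0,t-1),\ (0,1,t-1),\ (0,1,t),\ (1,1,t-q)&\text{if }t=k_1+1 .
\end{array}
$$
The right hand sides in \eqref{sizes} are nonnegative at these
vertices. By Remark \ref{tower}, applied twice, every vertex of
$\widehat K_t$ has $\theta\in\{0,1\}$. We also see that $K'_t$ is
nonempty and lies in the hyperplane $u=t-q$. In particular
$\dim K'_t<\dim K_t$.

On $g+\Z\sigma$ each function in the table is congruent to its offset
modulo $\Z$. Hence $K'_t$ is a flow polytope with base point in
$g+\Z\sigma$, and its flow points are all the points of
$K_t\cap(g+\Z\sigma)$. Thus the offsets are admissible.

Next we show that $K_t\cap\Z\sigma\subset K_t^0$. For $t>h_1$, the two
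applicable functions from the last three rows of the table take
nonnegative integral values at such a point, and their sum is at most
$1$. So one of them vanishes. For $t=h_1$, the numbers $h_1-u$ and
$z_v$, $v\in F_1\setminus\{v_0\}$, are $|F_1|$ nonnegative integers
with sum at most $h_1<|F_1|$. Again one of them vanishes.

Now we choose points and weights that do not depend on $\sigma$ or
$t$. Let
$$
B=\bigcup_\sigma (R_\sigma\cap\Z\sigma),\qquad
B'=\bigcup_\sigma \bigl(R_\sigma\cap(g+\Z\sigma)\bigr).
$$
Let $\omega$ be the weight $\sum_vz_v^2+u(z)^2+\pi_1(z)^2$ on
$B\cup B'$, followed by a pulling weight. On each of our flow
polytopes its quadratic part agrees with the weight in Lemma
\ref{flow} up to an affine function. So $(B,\omega)$ defines small
triangulations of the faces of $K_t$ in $K_t^0$, and $(B',\omega)$
defines a small triangulation of $K'_t$. Choose a linear form $\ell$
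on $\R^{d+2}$ that is generic for all $\sigma$ and $t$, and give
$B\cup B'$ the weight
$$
\Bigl(\,\sum_{t=h_1}^{k_1}\max(0,u-t),\ -\one_{B'},\
\ell\cdot\one_{B'},\ \omega\Bigr).
$$
The first entry cuts $R_\sigma$ into the $K_t$ and retains all points.
By Proposition \ref{shell} the remaining entries define a small
triangulation of each $K_t$. No maximal simplex lies in $K'_t$, and all
offsets are at most $1-\eps$. So all maximal simplices have
$\vol\le1-\eps$. Finally, a face of $R_\sigma$ meets $K_t$ in a face of
$K_t$, and therefore the triangulation of $R_\sigma$ is small as well.
\end{proof}

Proposition \ref{shell} accepts any small triangulation defined by
weights on the outer faces. For this reason all non-unimodular
simplices can be treated within the same cross section $Q$.

\begin{prop}
\label{allfaces}
For every subcomplex $\Gamma$ of $T$ there is a weighted set $(A,w)$
with $A\subset\Z^{d+2}\cap\bigcup_{\sigma\in\Gamma}Q_\sigma$ such that
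the following hold for all mixed $\sigma\in\Gamma$:
\begin{enumerate}
\item $(A,w)$ defines a small triangulation of $Q_\sigma$;
\item if $\mu(\sigma)>1$, then its maximal simplices have
$\vol\le1-\eps$.
\end{enumerate}
\end{prop}

\begin{proof}
We use induction on the number of faces of $\Gamma$. If all faces have
multiplicity $1$, take all flow points of the $Q_\sigma$ with the
weight $\sum_vx_v^2+\pi_1(x)^2$, followed by a pulling weight, and
apply Lemma \ref{flow}.

Otherwise choose $F\in\Gamma$ and $g$ by Lemma \ref{box}. Let
$\Gamma_0$ consist of the faces of $\Gamma$ that do not contain $F$.
The induction hypothesis gives a weighted set $(A_0,w_0)$ for
$\Gamma_0$. Take $(A',w')$ from Lemma \ref{inner}, and discard the
points whose support is not in $\Gamma$. We give $A=A_0\cup A'$ the
weight
$$
w=(-\one_{A'},\ \ell\cdot\one_{A'},\ w_0\cup w'),
$$
where $\ell$ is generic for all pairs $Q'_\sigma\subset Q_\sigma$. If
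$\sigma\in\Gamma_0$, then $Q_\sigma$ does not meet $A'$, and its
triangulation is unchanged.

Let $\sigma\in\Gamma$ be mixed and contain $F$. We describe
$K=Q_\sigma$ by the inequalities $x_v\ge0$ with offsets $q_v$, and by
$s\ge0$, $1-s\ge0$ with offsets $0$. Then $K'=Q'_\sigma$ is a flow
polytope with base point in $g+\Z\sigma$, and
$$
K^0=\bigcup_{v\in F}Q_{\sigma\setminus\{v\}}
=Q_\sigma\cap\bigcup_{\tau\in\Gamma_0}Q_\tau .
$$
With $y_v=x_v-\theta q_v$, the polytope $\widehat K$ is given by
$(\theta,s)\in[0,1]^2$, $y_v\ge0$ and
$$
\sum_{v\in\sigma_1}y_v=2d+s-\theta h_1,\qquad
\sum_{v\in\sigma_2}y_v=2d+1+s-\theta h_2 .
$$
The right hand sides are positive on the square, so the offsets are
admissible by Remark \ref{tower}. Proposition \ref{shell} and Lemma
\ref{inner} now give (1) and (2).
\end{proof}

\begin{thm}
\label{step}
Suppose that $P_1*P_2$ has a regular lattice triangulation with
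multiplicities at most $\mu$. Set
$$
\tilde P_1=2dP_1+(2d+1)P_2,\qquad \tilde P_2=(2d+1)P_1+(2d+2)P_2 .
$$
Then $\tilde P_1*\tilde P_2$ has a regular lattice triangulation with
multiplicities at most $\max(1,(1-\eps)\mu)$.
\end{thm}

\begin{proof}
Let $T$ be the given triangulation. The map
$(y,2d+s,2d+1+s)\mapsto(y,1-s,s)$ is an isomorphism of lattice
polytopes from $Q$ to $\tilde P_1*\tilde P_2$. Proposition
\ref{allfaces} for $\Gamma=T$ and Lemma \ref{glue} give a regular
lattice triangulation of $Q$.

A maximal simplex $\rho$ lies in $Q_\sigma$ for a maximal
$\sigma\in T$. Since $\pi_2-\pi_1$ maps $\Z\sigma$ onto $\Z$, the
lattice $D_\sigma$ has index $\mu(\sigma)$ in $\Z^{d+2}\cap\dir Q$.
Thus $\rho$ has multiplicity $\mu(\sigma)\vol(\rho)$. This is at most
$1$ if $\mu(\sigma)=1$, and at most $(1-\eps)\mu$ otherwise. The
multiplicity of a face of $\rho$ divides that of $\rho$.
\end{proof}

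Recall that $\gamma=(2d+5)\ln(4d+3)$.

\begin{cor}
\label{coprime}
Let $P\subset\R^d$ be a lattice $d$-polytope that has a regular lattice
triangulation into simplices of normalized volume at most $V$. Then
there are coprime integers $1\le a\le b\le V^\gamma$ such that
$(aP)*(bP)$ has a regular unimodular triangulation.
\end{cor}

\begin{proof}
The prisms over the simplices form a regular subdivision of
$P*P\cong P\times[0,1]$. Refine it by pulling its vertices. A
full-dimensional simplex spanned by vertices of such a prism has the
same normalized volume as the base. So all multiplicities are at most
$V$.

Starting from $(a,b)=(1,1)$, each application of Theorem \ref{step}
replaces $(a,b)$ by
$$
\tilde a=2d(a+b)+b,\qquad \tilde b=\tilde a+(a+b).
$$
We have $\gcd(\tilde a,\tilde b)=\gcd(b,a+b)=1$ and
$\tilde a\le \tilde b\le(4d+3)b$. Perform
$n=\lfloor(2d+5)\ln V\rfloor$ steps. Then
$(1-\eps)^nV\le e^{-\eps n}V<e^\eps<2$, so all multiplicities are $1$.
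Moreover $b\le(4d+3)^n\le V^\gamma$.
\end{proof}

\section{Initial ideals of multiples of polytopes}
\label{initial}

Let $\Bbbk$ be a field. For a lattice polytope $P$, the algebra
$\Bbbk[P]$ is the algebra of the monoid generated by the points
$(y,1)$, where $y$ runs through the lattice points of $P$. We write
$\Bbbk[P]=S/I_P$, where $S$ has one variable $X_y$ for each $y$. A
triangulation is \emph{flag} if its minimal nonfaces have two elements.

We use the following form of Sturmfels' correspondence
\cite[Chapter 8]{ST96}; see also \cite[Section 3]{BKR}. If an initial
ideal $\ini_<(I_P)$ is squarefree, then it is the Stanley--Reisner
ideal of a regular triangulation of $P$. This triangulation is
unimodular with respect to the affine lattice generated by the lattice
points of $P$.

A unimodular triangulation may have large minimal nonfaces. We remove
them in the dilation by forcing the supports of adjacent lattice
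points to be nested. In the next proposition the Cayley polytope of a
single polytope $P_1$ is $P_1\times\{1\}$, and the notation $C$,
$\pi$, $E_i$ has the corresponding meaning.

\begin{prop}
\label{flag}
Let $r\in\{1,2\}$, and let $P_1,\dots,P_r\subset\R^d$ be lattice
$d$-polytopes whose Cayley polytope has a regular unimodular
triangulation $T$. Let $P=\sum_ik_iP_i$ with integers $k_i\ge d+1$.
Then $I_P$ has an initial ideal generated by squarefree quadratic
monomials, and $P$ has a quadratic triangulation.
\end{prop}

\begin{proof}
Identify $mP$ with the fiber of $C$ over $m(k_1,\dots,k_r)$. Since $T$
is unimodular, the lattice points of $mP$ correspond to the vectors
$x\in\N^E$ with $\supp x\in T$ and $\sum_{v\in E_i}x_v=mk_i$ for all
$i$. Such a vector is a sum of $m$ vectors belonging to $P$. In
particular, the lattice points of $P$ generate the affine lattice
$\Z^d$, and it suffices to prove the assertion on $I_P$.

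For a lattice point $y$ of $P$ let $y^i\in\N^{E_i}$ be the part of its
coordinate vector on $E_i$. Identify $E_i$ with $\{1,\dots,|E_i|\}$.
For $a\in\N^{E_i}$ and $J\subset E_i$ set
$$
n(a)=|\supp a|,\qquad \bar a=a-\one_{\supp a},\qquad
\bar a(J)=\sum_{v\in J}\bar a_v .
$$
Let $f$ be a support function of $T$, extended homogeneously to $C$.
Choose injective functions $\kappa_i\colon\N^{E_i}\to\N$. We give $X_y$
the weights
\begin{gather*}
w_0=f(y),\qquad w_1=-\sum_in(y^i),\qquad w_2=-\sum_in(y^i)^2,\\
w_3=\sum_in(y^i)\sum_{v\in E_i}v\,\bar y^i_v,\qquad
w_4=\sum_i\sum_J\bar y^i(J)^2,\qquad
w_5=-\kappa_1(y^1)\kappa_2(y^2).
\end{gather*}
In $w_4$ the set $J$ runs through the intervals of $E_i$, and $w_5$ is
omitted if $r=1$. Let $<$ compare monomials by degree, then by
$w_0,\dots,w_5$ in turn, and finally by some fixed monomial order.

Suppose that $X_yX_z\notin\ini_<(I_P)$. Then it is the smallest
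monomial among the decompositions of $y+z$ into two lattice points of
$P$. We claim that the following conditions hold, where $a=y^i$ and
$b=z^i$ for any $i$:
\begin{enumerate}
\item[(a)] $\supp y\cup\supp z\in T$;
\item[(b)] one of $\supp a$ and $\supp b$ contains the other, and
$a_v+b_v\ge2$ implies $a_v,b_v\ge1$;
\item[(c)] if $n(a)>n(b)$, then $v\le v'$ for all $v\in\supp\bar a$ and
$v'\in\supp\bar b$, and likewise with $a$ and $b$ exchanged;
\item[(d)] if $n(a)=n(b)$, then $|\bar a(J)-\bar b(J)|\le1$ for all
intervals $J$;
\item[(e)] if $r=2$, then
$(\kappa_1(y^1)-\kappa_1(z^1))(\kappa_2(y^2)-\kappa_2(z^2))\ge0$.
\end{enumerate}

We have $f(y)+f(z)\ge f(y+z)$, with equality exactly when (a) holds.
So the decompositions minimizing $w_0$ are the splittings of the
coordinate vector of $y+z$. These can be chosen independently on each
$E_i$, and $w_1,\dots,w_4$ are minimized on each $E_i$ separately.

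Let $U=\{v:a_v+b_v\ge2\}$ and $W=\{v:a_v+b_v=1\}$. Then
$|U|+|W|\le d+1\le k_i$. The vector $a+b-2\cdot\one_U-\one_W$ is
nonnegative and supported on $U$. Any division of it into parts with
coordinate sums $k_i-|U|-|W|$ and $k_i-|U|$ gives a splitting of $a+b$
with supports $U\cup W$ and $U$. These splittings are exactly the
minimizers of $w_1$ and then $w_2$, which proves (b). If (c) failed for
some $v>v'$, then exchanging a unit of $\bar a$ at $v$ with a unit of
$\bar b$ at $v'$ would lower $w_3$. If $n(a)=n(b)$, then $w_3$ does not
depend on the division. List the elements of $E_i$ in increasing order
with multiplicities $\bar a+\bar b$, and deal them alternately to the
two parts. This minimizes all summands of $w_4$ simultaneously, and
(d) follows. Finally, exchanging $y^2$ and $z^2$ preserves
$w_0,\dots,w_4$, so the minimality of $w_5$ gives (e).

Let $L$ be the ideal generated by the quadratic monomials that violate
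one of (a)--(e). We have shown that $L\subset\ini_<(I_P)$. A square
$X_y^2$ satisfies all the conditions, so $L$ is squarefree. To prove
that $L=\ini_<(I_P)$, we show that the monomials outside $L$ are
linearly independent modulo $I_P$. In other words, we show that
$X_{y_1}\cdots X_{y_m}\notin L$ is determined by
$x=y_1+\dots+y_m$.

By (b) the supports of the $y_j^i$ form a chain for each $i$. Since
$r\le2$, the union of all the sets $\supp y_j$ is already the union of
at most two of them. It belongs to $T$ by (a). Hence the coordinate
vector of $x$ is the sum of those of the $y_j$.

Fix $i$ and write $a_j=y^i_j$. By (b), for each $v\in E_i$ the numbers
$(a_j)_v$ are all positive or all at most $1$. So exactly
$\min(x_v,m)$ of the supports contain $v$. As they form a chain, the
supports are the sets $\{v\in E_i:x_v\ge j\}$ for $j=1,\dots,m$. Thus
$x$ determines the supports and the vector $\sum_j\bar a_j$.

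Now group the $a_j$ by their supports, and list the elements of $E_i$
in increasing order with multiplicities $\sum_j\bar a_j$. By (c) the
groups, taken in order of decreasing support, occupy consecutive
segments of this list. Their lengths are known, since $\bar a_j$ has
coordinate sum $k_i-n(a_j)$. So $x$ determines the sum of the
$\bar a_j$ in each group.

Within a group consider the vectors of partial sums
$\bigl(\bar a_j(\{1,\dots,v\})\bigr)_v$. By (d), the difference of two
of them has all its entries in $\{0,1\}$ or all in $\{0,-1\}$.
Therefore they form a chain in the componentwise order, and their
entries in a given coordinate differ by at most $1$. Such a chain is
determined by its length and its sum. This shows that $x$ determines
the multiset of the $y_j^i$ for each $i$. If $r=2$, then (e) says that
the two multisets are matched in increasing order of $\kappa_1$ and
$\kappa_2$. Hence $x$ determines the monomial.
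\end{proof}

\begin{thm}
\label{main}
Let $P\subset\R^d$ be a lattice polytope of dimension $d\ge1$ and
normalized volume $V$, and let $\gamma=(2d+5)\ln(4d+3)$. Then $cP$ has
a regular unimodular flag triangulation for every integer
$$
c\ge(V^\gamma+d)^2,
$$
and $I_{cP}$ has an initial ideal generated by squarefree quadratic
monomials. One may replace $V$ by the largest normalized volume of a
simplex in any regular lattice triangulation of $P$.
\end{thm}

\begin{proof}
Every lattice polytope has a regular lattice triangulation, so we can
choose $a$ and $b$ as in Corollary \ref{coprime}. Then
$$
(a-1)(b-1)+(d+1)(a+b)=ab+d(a+b)+1\le(V^\gamma+d)^2\le c .
$$
Since $a$ and $b$ are coprime, every integer that is at least
$(a-1)(b-1)$ lies in $\N a+\N b$. Hence $c=k_1a+k_2b$ with integers
$k_1,k_2\ge d+1$. Now apply Proposition \ref{flag} with $P_1=aP$ and
$P_2=bP$.
\end{proof}

The theorem identifies the monoid algebras for which the quadratic
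initial ideals of high Veronese subalgebras can be chosen squarefree.
We present the Veronese subalgebra $R^{(c)}$ by one variable for each
monomial of degree $c$ in $R$.

\begin{cor}
Let $R=\Bbbk[M]$, where $M$ is a graded affine monoid generated in
degree $1$. The following are equivalent:
\begin{enumerate}
\item $\Proj R$ is normal;
\item for some $c\ge1$, the defining ideal of $R^{(c)}$ has a
squarefree monomial initial ideal;
\item for all large $c$, the defining ideal of $R^{(c)}$ has an initial
ideal generated by squarefree quadratic monomials.
\end{enumerate}
\end{cor}

\begin{proof}
We may assume that $M$ is generated by a subset of $\Z^d\times\{1\}$
that generates the group $\Z^{d+1}$, with $d\ge1$. Let $P\times\{1\}$
be its convex hull. If (1) holds, then $R$ agrees with its
normalization in all large degrees. So $R^{(c)}=\Bbbk[cP]$ for large
$c$, and Theorem \ref{main} gives (3). Clearly (3) implies (2). If (2)
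holds, then $R^{(c)}$ is normal by \cite[Proposition 13.15]{ST96}, and
hence so is $\Proj R=\Proj R^{(c)}$.
\end{proof}

\begin{rem}
If $P$ has a regular unimodular triangulation, then Proposition
\ref{flag} with $r=1$ shows that $cP$ has a quadratic triangulation
for all $c\ge d+1$. Thus a factor that depends only on $d$ and yields
regular unimodular triangulations for all lattice $d$-polytopes exists
if and only if there is such a factor for quadratic triangulations.
Theorem \ref{main} does not decide whether it exists, since our bound
depends on the volume. For unimodular covers a bound in terms of $d$
alone is known \cite{BG}.
\end{rem}

\begin{thebibliography}{99}

\bibitem{ALT}
K. Adiprasito, G. Liu and M. Temkin, \emph{Semistable reduction in
characteristic $0$}. Preprint, arXiv:1810.03131.

\bibitem{BG}
W. Bruns and J. Gubeladze, \emph{Unimodular covers of multiples of
polytopes}. Doc. Math. \textbf{7} (2002), 463--480.

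\bibitem{BGT}
W. Bruns, J. Gubeladze and N. V. Trung, \emph{Normal polytopes,
triangulations, and Koszul algebras}. J. Reine Angew. Math.
\textbf{485} (1997), 123--160.

\bibitem{BKR}
W. Bruns, R. Koch and T. R\"omer, \emph{Gr\"obner bases and Betti
numbers of monoidal complexes}. Michigan Math. J. \textbf{57} (2008),
71--91.

\bibitem{DRS}
J. A. De Loera, J. Rambau and F. Santos, \emph{Triangulations.
Structures for algorithms and applications}. Springer, 2010.

\bibitem{ERT}
D. Eisenbud, A. Reeves and B. Totaro, \emph{Initial ideals, Veronese
subrings, and rates of algebras}. Adv. Math. \textbf{109} (1994),
168--187.

\bibitem{HPPS}
C. Haase, A. Paffenholz, L. C. Piechnik and F. Santos, \emph{Existence
of unimodular triangulations -- positive results}. Mem. Amer. Math.
Soc. \textbf{270} (2021), no. 1321.

\bibitem{KS}
J.-M. Kantor and K. S. Sarkaria, \emph{On primitive subdivisions of an
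elementary tetrahedron}. Pacific J. Math. \textbf{211} (2003),
123--155.

\bibitem{KKMS}
G. Kempf, F. Knudsen, D. Mumford and B. Saint-Donat, \emph{Toroidal
embeddings I}. Lecture Notes in Math. \textbf{339}, Springer, 1973.

\bibitem{LIU}
G. Liu, \emph{Unimodular triangulations of sufficiently large
dilations}. Preprint, arXiv:2112.04654.

\bibitem{SZ}
F. Santos and G. M. Ziegler, \emph{Unimodular triangulations of
dilated $3$-polytopes}. Trans. Moscow Math. Soc. \textbf{74} (2013),
293--311.

\bibitem{SCH}
A. Schrijver, \emph{Theory of linear and integer programming}. Wiley,
1986.

\bibitem{ST96}
B. Sturmfels, \emph{Gr\"obner bases and convex polytopes}. Univ.
Lecture Ser. \textbf{8}, Amer. Math. Soc., 1996.

\end{thebibliography}

\end{document}
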